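\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\fl}{\mathrm{flat}}
\newcommand{\nm}[1]{\Vert #1\Vert}

\begin{document}
\title{Calibrated torus fibrations of compact orbifolds\\ with holonomy $G_2$ and $\Spin(7)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

According to the SYZ conjecture \cite{SYZ}, a Calabi--Yau manifold near a large complex structure limit should be fibred by special Lagrangian tori. Acharya \cite{Ach} proposed the same picture in exceptional holonomy, with coassociative four-tori or associative three-tori in the $G_2$ case and Cayley four-tori in the $\Spin(7)$ case; see also \cite{GYZ,LL}. In this paper we construct fibrations of all three kinds, singular fibres included, on compact orbifolds whose holonomy is exactly $G_2$ or $\Spin(7)$.

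On compact manifolds of full holonomy, coassociative and Cayley fibrations always have singular fibres \cite{Bar,LMR}, and these are the main difficulty. Liu \cite{Liu} studied the topology of the natural fibrations of Joyce's manifolds, and Goldstein \cite{Gol} obtained a coassociative torus fibration for a closed $G_2$-structure with torsion. For torsion-free structures the closest earlier work is that of Englebert \cite{Eng}, who follows a programme of Kovalev \cite{Kov}: glue holomorphic fibrations, then show that the result survives the removal of the torsion. There the fibres are K3 surfaces with isolated conical singularities.

We use the same strategy, but tori raise two new problems. The deformation problem of a Cayley torus with trivial normal bundle, like that of any associative, has index zero, so even the smooth fibres are obstructed. Moreover the holomorphic models degenerate to the product of a singular curve and a two-torus, whose singularities are not isolated. Our first result deals with both problems. It concerns the product $W=X\times T^2\times\C$, where $t:X\to\C$ is a hyperk\"ahler elliptic surface obtained by contracting the central curve of a fibre of type $I_0^*$. Let $H$ be the finite group generated by the two-torsion translations of the elliptic curves and by the inversion of the four-tori.

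\begin{thm}\label{intro_stability}
Let $\Phi'$ be an $H$-invariant $\Spin(7)$-structure on $W$ which is sufficiently close to the product structure. Then on a fixed neighbourhood of the singular fibres there is a bi-Lipschitz open embedding, close to the identity, which takes every fibre of $W\to\C^2$ to a $\Phi'$-Cayley.
\end{thm}

The precise statement is Theorem \ref{stability}. The inversion acts by opposite signs on deformations and obstructions, so the invariant problem is unobstructed of index four. The translations force the four components of a singular fibre to keep meeting along a common two-torus. A nearby smooth fibre has a thin neck along this torus, and its width becomes an unknown function. The hardest point is to exclude the folding described in \cite[Section 3.2]{Eng}. The implicit function theorem locates the fibre over $t$ only up to an error a little smaller than $|t|^{1/2}$, while its distance from the singular fibre is about $|t|$. We reduce the error to a small multiple of $|t|$ by estimating the moments of the source that the neck creates on the singular fibre.

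Gluing $W$ into flat orbifolds, we then prove:

\begin{thm}\label{intro_spin7}
There is a compact $8$-orbifold with holonomy $\Spin(7)$ which has a fibration by Cayley four-tori.
\end{thm}

\begin{thm}\label{intro_g2}
There are compact $7$-orbifolds $M_a$ and $M_b$ with holonomy $G_2$ such that:
\begin{itemize}
\item[(a)] $M_a$ has a fibration by coassociative four-tori over $S^3$, whose discriminant is the Borromean rings;
\item[(b)] $M_b$ has a fibration by associative three-tori over a closed four-manifold.
\end{itemize}
Each is smooth except along three disjoint three-manifolds, where the transverse singularity is $\C^2/\{\pm1\}$.
\end{thm}

To our knowledge these are the first calibrated torus fibrations of compact spaces with holonomy $G_2$ or $\Spin(7)$, and (b) is the first associative fibration of such a space. By contrast, a family of associatives is usually expected to break up under perturbation into the critical points of a function on the family \cite{DPW}. Note that our examples are orbifolds. The proof uses their singularities, and we do not obtain such a fibration on a smooth compact manifold; see Remark \ref{manifolds}.

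\subsubsection*{Notation}
We write $A\lesssim B$ if $A/B$ is bounded independently of the parameters in play, and $A\approx B$ if in addition $B\lesssim A$. Objects on an orbifold are equivariant objects in its charts. The holonomy of an orbifold is that of its smooth part.

\section{Preliminaries}

\subsection{$\Spin(7)$ and Cayley Geometry}

We refer to \cite{HL,Joy} for the following facts. The Cayley planes of a $\Spin(7)$-structure on $\R^8$ form a submanifold of codimension four in the oriented Grassmannian. An oriented two-plane $P$ determines a complex structure $J_P$ on $P^\perp$, and for a two-plane $\ell\subset P^\perp$ the sum $P\oplus\ell$ is Cayley exactly when $\ell$ is a complex line. A Calabi--Yau fourfold has the Cayley form $\frac12\omega^2+\mathrm{Re}\,\Omega$, and its complex surfaces are Cayley.

In $\C^4$ with coordinates $(x,y,z,w)$, consider graphs of functions $(y,w)$ of $(x,z)$. The linearised Cayley equation \cite{McL,Moo} is
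\begin{equation}\label{flat_eq}
h_x-y_{\bar z}=0,\qquad y_{\bar x}+h_z=0,\qquad\text{where } h=c\bar w
\end{equation}
and the unit complex number $c$ is fixed by the phase of $\Omega$. Hence, for graphs of small slope and structures near the standard one, the Cayley condition can be solved for $(y_{\bar x},w_{\bar x})$ as a smooth function of the rest of the one-jet. We call this the \textbf{solved form} of the equation.

Let $T=\C/\Z[i]$, with coordinate $z$, and let $C$ be a compact connected holomorphic curve in a hyperk\"ahler surface $(X,\omega_X,\Omega_X)$. A normal field $v$ along $C\times T\times\{s\}\subset X\times T\times\C$ amounts to the $(1,0)$-form $\eta=v\lrcorner\,\Omega_X$ along $C$ and a function $h=c\bar w$. With suitable normalising constants, \eqref{flat_eq} gives the \textbf{Cayley operator}
\begin{equation}\label{D}
D(\eta,h)=(g_1,g_2)=(\partial h-\partial_{\bar z}\eta,\ \partial^*\eta-\partial_zh),
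\end{equation}
where $\partial$ acts along $C$. Both $D^*D$ and $DD^*$ are diagonal and equal to a multiple of the Laplacian. In particular
\begin{equation}\label{scalar}
\tfrac14\Delta h=\partial^*g_1+\partial_{\bar z}g_2 .
\end{equation}
The kernel and the cokernel of $D$ each consist of the pairs formed by a holomorphic one-form on $C$ and a constant.

\subsection{The model elliptic surface}

Let $q=x_1^4+x_2^4$ and put
\[
X=\{([x_1:x_2:x_3],t)\in\mathbb P(1,1,2)\times\C:\ q(x_1,x_2)=t\,x_3^2\}.
\]
Denote the fibres of $t$ by $C_t$. The chart $x_3=1$ is $\C^2/\{\pm1\}$ with $t=q$. Its origin $o$ is the only singular point of $X$, and its complement consists of four sections. We identify $E=C_1$ with $\C/\Z[i]$, with coordinate $\zeta$, so that these sections meet $E$ in its two-torsion subgroup $E[2]$. Dilation of $\C^2$ by $\sqrt a$ maps $E$ to $C_{a^2}$, so that
\[
X\setminus C_0\simeq(\C^*\times E)/\{\pm1\},\qquad t=a^2 .
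\]
The form $\Omega_X=da\wedge d\zeta$ is a constant multiple of $dx_1\wedge dx_2$, hence a holomorphic volume form on $X$.

The orbifolds $X$ and $(\C\times E)/\{\pm1\}$ have the same minimal resolution, an elliptic surface with a fibre of type $I_0^*$. The first arises by contracting the central curve and the second by contracting the other four. Therefore the finite group $G$ generated by the translations $E[2]$ and the maps $(a,\zeta)\mapsto(a,-\zeta)$ and $(a,\zeta)\mapsto(\bar a,\bar\zeta)$ acts on $X$. In the chart it acts by unitary and antiunitary maps. The subgroup $E[2]$ lifts to the quaternion group $Q_8$, generated by $(ix_1,-ix_2)$ and $(x_2,-x_1)$, which permutes the four lines of $\{q=0\}$ transitively.

Let $\hat C$ be the component of $C_0$ which meets the section $\zeta=0$. It is a sphere with one orbifold point of order two. Choose unitary coordinates $(x,y)$ on $\C^2$ in which $\hat C=\{y=0\}$. Since $q$ is a constant multiple of $x^3y(1+O(y/x))$, the map $(x,y)\mapsto y\,dx$ extends over $x=\infty$ and identifies a neighbourhood of $\hat C$ with a neighbourhood of the zero section of $T^*\hat C$.

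The next lemma is an orbifold version of the known existence results for ALG metrics \cite{BM,Hei}. We include a proof by the usual method. Let $\omega_0$ be the flat K\"ahler form on $X\setminus C_0$.

\begin{lem}\label{ALG}
There is a $G$-invariant K\"ahler metric on the orbifold $X$ whose K\"ahler form satisfies $\omega_X^2=\omega_0^2$, and such that $\omega_X-\omega_0$ decays exponentially in $|a|$ with all derivatives. Its holonomy algebra is $\mathfrak{su}(2)$.
\end{lem}

\begin{proof}
The line bundle of the divisor $\{x_3=0\}$ has a Hermitian metric of positive curvature on $X$. Over $X\setminus C_0$ it has another whose curvature is a multiple of $\omega_0$. Thus $\omega_0=\omega'+i\partial\bar\partial h$ on $X\setminus C_0$, for a K\"ahler form $\omega'$ on $X$, and we may average these data over $G$. Put
\[
\omega_1=\omega'+i\partial\bar\partial(\chi h)+t^*\beta ,
\]
where $\chi(|t|)$ rises from $0$ near $t=0$ to $1$, and $\beta$ is a radial two-form with compact support in $\C^*$. This form is positive on the fibres, so it is K\"ahler if $\beta\geq 0$ is large on the support of $d\chi$. By making $\beta$ slightly negative on a large annulus further out, we also arrange $\int(\omega_1^2-\omega_0^2)=0$. We have $\omega_1=\omega_0$ outside some $K=\{|t|\le R\}$.

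Make this modification at all four singular fibres of $(\C/2n\Z[i]\times E)/\{\pm1\}$, for large $n$. Yau's theorem for compact orbifolds \cite[Section 6.5]{Joy} gives a unique $u_n$ with $(\omega_1+i\partial\bar\partial u_n)^2=\omega_0^2$ and $\int_Ku_n=0$. By uniqueness it is invariant under $G$ and under the translations which permute the four copies of $K$. Multiplying the equation by $u_n|u_n|^{p-2}$ and integrating by parts gives
\[
\int\big|\nabla|u_n|^{p/2}\big|^2\lesssim p\int_K|u_n|^{p-1}\qquad(p\ge2).
\]
The case $p=2$ and the Poincar\'e inequality on $K$ bound $\int|\nabla u_n|^2$. Moser iteration with the Sobolev inequality on $K$ then bounds $\sup_K|u_n|$, and the maximum principle extends this bound to the complement of the four copies of $K$. The metrics $\omega_1$ have uniformly bounded geometry, so the second and higher order estimates are uniform in $n$. A subsequence converges to a solution $u$ on $X$ with bounded derivatives and finite energy. Hence $\nabla^ku\to0$ at infinity for $k\ge1$. Set $\omega_X=\omega_1+i\partial\bar\partial u$.

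On the end, a derivative $v$ of $u$ along $E$ is $\omega_X$-harmonic and has mean zero on each fibre. On flat $\C\times E$, a bounded harmonic function with this property vanishes. By compactness there is therefore an $r$ such that $\sup_{|a|\ge R'+r}|v|\le\frac12\sup_{|a|\ge R'}|v|$ for all large $R'$. So $v$ and its derivatives decay exponentially. The Monge--Amp\`ere equation writes $u_{a\bar a}$ as a sum of terms containing a derivative along $E$, so it decays exponentially too.

Finally, $X$ is not flat, since it contains the minimal surface $\hat C$ of positive Euler characteristic. A non-flat hyperk\"ahler metric in dimension four has holonomy algebra $\mathfrak{su}(2)$.
\end{proof}

\subsection{Fibrations}

\begin{dfn}
A \textbf{fibration by calibrated tori} of a compact orbifold $M$ is a continuous open surjection $M\to B$ such that every fibre is a finite union of compact calibrated suborbifolds, and which is a smooth torus bundle outside a closed subset of $B$ of codimension at least two, the \textbf{discriminant}.
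\end{dfn}

Every point thus lies on exactly one fibre, as for the strong fibrations of \cite{Eng}.

Our local model is the product $W=X\times T\times\C$, with points $(p,z,s)$, with its Cayley form $\Phi$, and with the holomorphic fibration $(t,s):W\to\C^2$. Its singular set is $\Sigma=\{o\}\times T\times\C$. Let $\iota$ be the involution $(\zeta,z)\mapsto(-\zeta,-z)$, and let $H=E[2]\times\langle\iota\rangle$. This group preserves $\Phi$ and every fibre. The \textbf{zero section} $Z=\{\zeta=z=0\}$ is a component of the fixed set of $\iota$. A \textbf{symmetry} of $W$ is a map which preserves $\Phi$ and $Z$ and is the product of an element of $G$, an isometry of $T$ and an isometry of $\C$.

A normal field along a fibre is $\iota$-invariant when $\iota^*\eta=-\eta$ and $\iota^*h=h$. In \eqref{D} we then have $\iota^*g_1=g_1$ and $\iota^*g_2=-g_2$. Holomorphic one-forms on $C_t$ are odd and constants are even, so all such pairs $(g_1,g_2)$ are orthogonal to the cokernel. Hence \emph{$D$ is surjective on invariant sections}, both on $C_t\times T$ for $t\ne0$ and on $\hat C\times T$.

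\begin{lem}\label{smooth}
Consider either $\{|t|>t_1\}\subset W$ with $t_1>0$, or $S\times T^4$, where $S$ is $\R^4$ or the Eguchi--Hanson space and $\iota=-1$ on the flat torus $T^4$. Let $\Phi'$ be $\iota$-invariant and sufficiently close to the product structure in $C^m$, for $m$ large, on a neighbourhood of fixed size of a fibre. Then each nearby point of $Z$ lies on a unique $\iota$-invariant $\Phi'$-Cayley in a fixed $C^2$-neighbourhood of the fibre through that point. These Cayleys are the images of the fibres under a smooth open embedding which is $C^2$-close to the identity. The constants do not depend on the fibre.
\end{lem}

\begin{proof}
On $\{\mathrm{pt}\}\times T^4$ the operator $D$ has constant coefficients and maps even sections onto odd ones. So in all cases $D$ is surjective on invariant sections, and evaluation at the point of $Z$ identifies its kernel with the tangent space of $Z$. Apply the implicit function theorem, with that point as a parameter, to the invariant normal fields which vanish there. The constants are uniform because the models are asymptotically flat.
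\end{proof}

\section{Stability of fibrations}

Let $\Phi'$ be an $H$-invariant $\Spin(7)$-structure on $\{|t|<1\}\subset W$, not necessarily torsion-free, with $\epsilon=\nm{\Phi'-\Phi}_{C^m}>0$ small. Write $\Phi'=\exp(S)^*\Phi$ for a small field of endomorphisms $S\perp\mathfrak{spin}(7)$, and put $\Phi_\lambda=\exp(\lambda S/\epsilon)^*\Phi$. Then $\Phi_0=\Phi$ and $\Phi_\epsilon=\Phi'$, and the family is bounded in $C^m$, jointly in $\lambda$, independently of $\Phi'$. We work with $0\le\lambda\le\lambda_0$ and $|t|<t_0$ for small constants $\lambda_0,t_0$.

A function is \textbf{uniformly smooth} if its derivatives, up to the order needed, are bounded independently of $\Phi'$, $\lambda$, $t$ and $s$. The proof uses a fixed finite number of derivatives, and $m$ is chosen accordingly. All cut-off functions and other auxiliary data are chosen compatibly with $H$ and the symmetries.

\subsection{The singular fibres}\label{singular}

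Put $\hat N=\hat C\times T$. A small section $U=(y,w)$ of $T^*\hat C\oplus\C$ defines the graph $(x,z)\mapsto((x,y),z,s+w)$. Let $\mathcal E_{\lambda,s}(U)=0$ be its Cayley equation in solved form. Fix a smooth probability density $\mu$ on $\hat N$ which is independent of $z$ and supported in $1<|x|<2$. As $\hat C$ has no holomorphic one-forms, $D$ is an isomorphism on the invariant sections with $\int w\,d\mu=0$. The implicit function theorem gives $\iota$-invariant solutions $U_s=(y_s,w_s)$, uniformly smooth in $(\lambda,s)$ and zero for $\lambda=0$. We call their graphs and the translates of these by $E[2]$ the \textbf{sheets}.

In the orbifold chart $y_s$ is odd in $x$ and $w_s$ is even. So the sheet meets $\Sigma$ in the torus $z\mapsto(o,z,s+w_s(0,z))$. Since $E[2]$ fixes $\Sigma$ pointwise, all four sheets contain this torus.

We now make two changes of coordinates. Both are equivariant, uniformly smooth and equal to the identity for $\lambda=0$. Pulling back by $(p,z,s)\mapsto(p,z,s+w_s(0,z))$, we arrange $w_s(0,z)=0$. Next, at a point of $\Sigma$ let $P$ be the tangent plane of $T$. Invariance under $-1\in Q_8$ shows that $\C^2$ is orthogonal to $\Sigma$ for the metric of $\Phi_\lambda$, and that $J_P$ restricts to a complex structure $J$ on $\C^2$. The map $\frac12(1-JJ_0)$ intertwines the standard structure $J_0$ with $J$. We cut it off away from $\Sigma$ and pull back once more. We may thus assume:
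\begin{equation}\label{normalisation}
\text{along $\Sigma$, for $\ell\subset\C^2$, the plane $P\oplus\ell$ is $\Phi_\lambda$-Cayley exactly when $\ell$ is complex.}
\end{equation}
Applied to the tangent plane of a sheet, this gives
\begin{equation}\label{sheet}
y_s=c(\lambda,s,z)\,x+O(|x|^3),\qquad w_s=O(|x|^2),\qquad c(\lambda,s,z)\in\C .
\end{equation}

Next we extend the sheets to an approximate fibration. Let $0<\rho\le1$ be a smooth radial function on $X\setminus\{o\}$, equal to $|(x,y)|$ near $o$ and to $1$ outside the unit ball. Let $\cU$ be a thin dilation-invariant neighbourhood of $C_0\setminus\{o\}$. On the component around $\hat C$ let $\pi(x,y)=x$, and extend $\pi$ and $w_s$ to the other three components using $E[2]$. Choose a field of \textbf{horizontal} complex lines on $X\setminus\{o\}$ which is transverse to the fibres, invariant under dilations, and equal to $\ker d\pi$ on $\cU$. The horizontal lift of $\partial_t$ has length $\approx\rho^{-3}$. For $\xi\in\C$ with $|\xi|/\rho(p)^4$ small, let $e(p,\xi)$ be the endpoint of the horizontal lift at $p$ of the segment from $t(p)$ to $t(p)+\xi$.

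Let $\chi_1$ be a cut-off function supported in a tubular neighbourhood of $\hat C$ and equal to $1$ near $\hat C$. The function
\[
t_s=t\prod_{g\in E[2]}g^*\big(1-\chi_1\,y_s/y\big)
\]
on $X\times T$ is uniformly smooth. Indeed near $o$ it is a constant multiple of the product of the four translates of $y-y_s$. It vanishes on the sheets, and by \eqref{sheet} it has the form $t_s=q_{\lambda,s,z}+O(\rho^6)$ for a \emph{holomorphic} quartic $q_{\lambda,s,z}$ close to $q$. Define
\[
\Psi(p,z,s)=\big(e(p,\xi_0),\ z,\ s+\chi_2(p)\,w_s(\pi p,z)\big),\qquad\text{where }\ t_s(e(p,\xi_0),z)=t(p).
\]
Here $\chi_2$ is a dilation-invariant cut-off function supported in $\cU$ and equal to $1$ near $C_0\setminus\{o\}$. The last equation determines $\xi_0/\rho^4$ as a uniformly smooth function in polar coordinates on $\C^2$, up to and including $\rho=0$. It follows that $d\Psi$ is uniformly smooth in polar coordinates and that $|d\Psi-\id|\lesssim\lambda$. The map $\Psi$ takes each singular fibre onto the union of the corresponding four sheets.

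\subsection{The nearly singular fibres}

For $t\ne0$ put
\[
N_t=C_t\times T,\qquad\delta=|t|^{1/4},\qquad\sigma=\delta/\rho\lesssim1 .
\]
The metrics $\hat g=\rho^{-2}g_{C_t}+g_T$ have uniformly bounded geometry. Locally in $t$ we identify $N_t$ with $E\times T$ by dilation. A derivative in $\log t$ is then a derivative along the dilation vector field, which is smooth in polar coordinates.

To a function $v=(\xi,w):N_t\to\C^2$ we associate the embedding
\begin{equation}\label{u}
u(p,z,s)=\Psi(e(p,\xi),z,s)+(0,0,w).
\end{equation}
We regard $v$ as a normal field, so that $|v|\approx\rho^{-3}|\xi|+|w|$, and we write $jv=(v/\rho,dv)$. Pointwise norms are always taken in the metric of $W$. Let $F(v)=0$ be the Cayley equation of \eqref{u}, solved for the $\bar\partial$-derivative of $v$ along $C_t$. For small $jv$, the section $F(v)$ is a uniformly smooth function of $jv$, of the point of $(N_t,\hat g)$, and of $(\lambda,s,\log t)$. For $\lambda=0$ we have $F(0)=0$, with linearisation $D$.

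A change in the width of the neck creates only a small error, even if it varies along $T$.

\begin{lem}\label{neck}
For small $\varphi:T\to\C$ we have $F(t\varphi,0)=\delta\sigma^3\mathcal F(\varphi,d\varphi)$, where $\mathcal F$ is uniformly smooth in $(\varphi,d\varphi)$, in the point of $(N_t,\hat g)$ and in $(\lambda,s,\log t)$.
\end{lem}

\begin{proof}
Regard $F(t\varphi,0)$ as a function of $p\in X\setminus\{o\}$ and of $(z,s,\lambda,\varphi,d\varphi)$. It is uniformly smooth in polar coordinates. It vanishes where $t/\rho^4=0$, because the sheets are Cayley. It also vanishes where $\rho=0$: there the tangent plane is the sum of $P$ and a tangent line to a level set of $q_{\lambda,s,z}$, and this is Cayley by \eqref{normalisation}. The two loci are cut out transversely and meet transversely. So the function equals $\rho^{-3}(t\mathcal F_1+\bar t\mathcal F_2)$ with $\mathcal F_1,\mathcal F_2$ uniformly smooth, and $\rho^{-3}|t|=\delta\sigma^3$.
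\end{proof}

Accordingly we split $v=(t\varphi,0)+v'$, where $t\varphi(z)$ is the mean of $\xi$ over $E\times\{z\}$ for the flat measure. Fix a large integer $k$. For a small $\kappa>0$, chosen in the next proof, put
\[
\nm{g}_{\cY}=\nm{\delta^{-1}\sigma^{-1-\kappa}g}_{L^2_k(\hat g)},\qquad
\nm{v}_{\cX}=\nm{\varphi}_{L^2_{k+1}(T)}+\nm{jv'}_{\cY}.
\]
The spaces $\cX$ and $\cY$ consist of $H$-invariant sections. In $\cX$ we also require $\int_T\varphi=0$ and $\int w\,d\mu=0$, where $\mu$ is pulled back to $N_t$ by $\pi$.

\begin{prop}\label{linear}
For small $\kappa>0$ the operator $D:\cX\to\cY$ is an isomorphism, and its inverse is bounded uniformly in $t$.
\end{prop}

\begin{proof}
We know that $D$ is surjective, and the two normalisations remove its kernel. For the estimate we work on $C=C_t/E[2]$. This curve consists of a punctured torus of size $\delta$, a single long annulus, and a disc of size one. Divide it into connected pieces $A_j$ on which $\rho\approx2^j\delta$. After rescaling, the pieces and the unions of consecutive pieces satisfy a uniform Poincar\'e inequality. Unmarked norms below are $L^2$ norms for the induced metric. We first prove three inequalities.

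\emph{Functions on $C$.} For $0<\beta<1$ we have
\begin{equation}\label{hardy}
\nm{\rho^{\beta-1}(h-h_\mu)}\lesssim\nm{\rho^\beta dh},
\end{equation}
where $h_\mu$ is the $\mu$-mean of $h$ over $C$. Indeed, the means of $h$ on $A_j$ and $A_{j+1}$ differ by $\lesssim\nm{dh}_{L^2(A_j\cup A_{j+1})}$. Summing from the outer disc, we bound the left side on $A_j$ by a multiple of $\sum_{i\ge j}2^{-\beta(i-j)}\nm{\rho^\beta dh}_{L^2(A_i)}$. Young's inequality gives \eqref{hardy}.

\emph{One-forms on $C$.} Let $\alpha=\Omega_X/dt$ be the holomorphic one-form, so that $|\alpha|\approx\rho^{-3}$. For $0<\beta<1$ and $(1,0)$-forms $\eta\perp\alpha$ we have
\begin{equation}\label{forms}
\nm{\rho^{\beta-1}\eta}\lesssim\nm{\rho^\beta\partial^*\eta}.
\end{equation}
To see this, write an arbitrary $(1,0)$-form as $\gamma=c\alpha+\partial h$. The map $\gamma\mapsto dh$ is a fixed Calder\'on--Zygmund operator on the flat torus. Such an operator is bounded on $L^2$ with any Muckenhoupt $A_2$ weight, with a bound depending only on the $A_2$ constant \cite{CF}. We have $\rho\approx\delta(\mathrm{dist}(\zeta,E[2])+\delta^2)^{-1/2}$, so the weights $\rho^{2-2\beta}$ are uniformly $A_2$. As $L^2$ norms of one-forms are conformally invariant, $\nm{\rho^{1-\beta}dh}\lesssim\nm{\rho^{1-\beta}\gamma}$. By \eqref{hardy} with $1-\beta$ in place of $\beta$,
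\[
|\langle\eta,\gamma\rangle|=|\langle\partial^*\eta,h-h_\mu\rangle|\lesssim\nm{\rho^\beta\partial^*\eta}\,\nm{\rho^{1-\beta}\gamma},
\]
and \eqref{forms} follows by duality.

\emph{Exact forms on $C\times T$.} Let $\Pi$ be the orthogonal projection onto exact one-forms. For small $\kappa>0$ we have
\begin{equation}\label{projection}
\nm{\rho^\kappa\Pi\gamma}\lesssim\nm{\rho^\kappa\gamma}.
\end{equation}
We use hole filling \cite{Wid}. If $\gamma$ is supported in $\{\rho\ge r'\}$, then $\Pi\gamma=dh$ with $h$ harmonic on $\{\rho<r'\}$. Put $I(r)=\int_{\rho\le r}|dh|^2$. For $\delta\ll r\ll r'$, let $c(z)$ be the mean of $h(\cdot,z)$ on the annulus $\{r\le\rho\le2r\}$, and let $\chi$ fall from $1$ to $0$ across it. Test $\Delta h=0$ against $\chi^2(h-c)$. The Poincar\'e inequality on the annulus and the bound $\int\chi^2|dc|^2\lesssim I(2r)-I(r)$ give $I(r)\lesssim I(2r)-I(r)$. Iteration yields $I(r)\lesssim(r/r')^{2\nu}\nm{\gamma}^2$ for some fixed $\nu\in(0,1)$. Since $\Pi$ is self-adjoint, its block from $A_i\times T$ to $A_j\times T$ has norm $\lesssim2^{-\nu|i-j|}$. This proves \eqref{projection} for $\kappa<\nu$.

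Now let $Dv=(g_1,g_2)$ as in \eqref{D}, with $\eta=\xi\alpha$. On each curve $C\times\{z\}$, the orthogonal projection of $g_1$ onto $\C\alpha$ is $-t\varphi_{\bar z}\alpha$. Since $|t\alpha|\approx\delta\sigma^3$, the Cauchy--Schwarz inequality gives
\[
|\varphi_{\bar z}|\lesssim\delta^{-2-\kappa}\nm{\rho^\kappa g_1}_{L^2(C\times\{z\})},
\]
and similarly for derivatives along $T$. For $k=0$ the $\cY$-norm of $g$ is a constant multiple of $\delta^{-2-\kappa}\nm{\rho^\kappa g}$. Thus $\nm{\varphi}_{L^2_{k+1}}\lesssim\nm{Dv}_\cY$. Also $\nm{D(t\varphi,0)}_\cY\lesssim\nm{\varphi}_{L^2_{k+1}}$, so we may assume $\varphi=0$. Then $\eta\perp\alpha$ on every curve.

By \eqref{scalar} we have $dh=\Pi\gamma$ with $|\gamma|\lesssim|Dv|$, so \eqref{projection} bounds $\nm{\rho^\kappa dh}$ by $\nm{\rho^\kappa Dv}$. Then \eqref{hardy} and the Poincar\'e inequality on $T$ bound $\nm{\rho^{\kappa-1}h}$. As $\partial^*\eta=g_2+\partial_zh$, inequality \eqref{forms} bounds $\nm{\rho^{\kappa-1}\eta}$. Interior estimates on balls of radius $\approx\rho$ bound $\nm{\rho^\kappa dv}$. This is the case $k=0$.

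The operator $D$ commutes with translations of $T$, so the same estimate holds for all derivatives of $v$ along $T$. The part of $\rho D$ which differentiates along $C$ is uniformly elliptic on $(C,\rho^{-2}g_C)$. The remaining derivatives are therefore controlled by induction on the number of derivatives along $C$.
\end{proof}

\begin{prop}\label{existence}
For $\lambda\le\lambda_0$ and $0<|t|<t_0$ the equation $F(v)=0$ has a unique solution in a fixed small ball of $\cX$. It is uniformly smooth in $(\lambda,s,\log t)$ as an element of $\cX$, and vanishes for $\lambda=0$.
\end{prop}

\begin{proof}
By Lemma \ref{neck} and the fundamental theorem of calculus,
\[
F(v)=\delta\sigma^3\mathcal F(\varphi,d\varphi)+\mathcal F'\big(j(t\varphi,0),jv'\big)\cdot jv'
\]
with $\mathcal F'$ uniformly smooth. Both arguments of $\mathcal F'$ have $L^2_k(\hat g)$ norm $\lesssim\nm v_\cX$, and $\sigma^{2-\kappa}$ is bounded in $L^2_k(\hat g)$. The Sobolev multiplication and composition estimates are uniform by bounded geometry. Hence $F$ is a uniformly smooth map from a fixed ball of $\cX$ to $\cY$, jointly in $(\lambda,s,\log t)$. Here the spaces $\cX$ for nearby $t$ are identified by subtracting from $w$ its $\mu$-mean, which is a uniformly smooth operation. Proposition \ref{linear} and the implicit function theorem finish the proof.
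\end{proof}

For the rest of this section, $O(\cdot)$ denotes a pointwise bound which also holds for the derivatives with respect to $\hat g$ and $(\lambda,s,\log t)$, up to the order needed. By the Sobolev embedding theorem our solution satisfies
\begin{equation}\label{crude}
\varphi=O(1),\qquad v'=O(\rho^2\sigma^{2+\kappa}).
\end{equation}

\subsection{Motion normal to the discriminant}

Away from the neck, $N_t$ lies at distance about $|t|\rho^{-3}$ from the singular fibre. For $\rho\approx1$ this is $\delta^4$, whereas \eqref{crude} allows an error of $\delta^{2+\kappa}$. So we cannot yet tell that the new fibres are disjoint. From now on $\partial_t$ denotes the horizontal derivative. The field $t\partial_t$ differs from the derivative in $\log t$ used above by a vertical field of length $O(\rho)$, so it also preserves bounds of the form $O(\cdot)$.

\begin{prop}\label{sharp}
The solution of Proposition \ref{existence} satisfies
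\[
|v|+|t\,\partial_tv|+|\bar t\,\partial_{\bar t}v|\lesssim\lambda\,|t|\,\rho^{-3}.
\]
\end{prop}

\begin{proof}
Since $v=0$ for $\lambda=0$, it suffices to bound $\partial_\lambda v$ and its derivatives in $\log t$ by $\delta^4\rho^{-3}$. Where $\rho\lesssim\delta$ this follows from \eqref{crude}. Elsewhere we compare the fibre with a sheet.

\emph{Step 1: the form of the equation near $\Sigma$.} In any unitary coordinates $(x,y)$ on $\C^2$, the solved form of the Cayley equation for a graph $((x,y),z,s+w)$ of small slope is
\[
y_{\bar x}=A,\qquad w_{\bar x}=B .
\]
Here $A$ and $B$ are uniformly smooth functions of $(\lambda,s,z,y_x)$ and of
\[
\mathbf o=(x,y,w_x,d_Ty),\qquad\mathbf e=(w,d_Tw),
\]
where $d_T$ is the derivative along $T$. Invariance under $-1\in Q_8$ shows that $A$ is even in $\mathbf o$ and $B$ is odd. By \eqref{normalisation}, $A$ vanishes when $\mathbf o=0$ and $\mathbf e=0$. Consequently
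\begin{equation}\label{graded}
r^{-2}A(r\mathbf o,r^2\mathbf e)\quad\text{and}\quad r^{-1}B(r\mathbf o,r^2\mathbf e)
\end{equation}
are uniformly smooth for bounded $(\mathbf o,\mathbf e)$, uniformly in small $r>0$. By \eqref{sheet} and \eqref{crude}, both the sheets and our fibre have $\mathbf o=O(\rho)$ and $\mathbf e=O(\rho^2)$. In particular $A=O(\rho^2)$ on them.

\emph{Step 2: the flux through the neck.} Return to the coordinates in which $\hat C=\{y=0\}$. For a large constant $R$, one of the four ends of our fibre is the graph of $U_s+V$ over $\{|x|\ge R\delta\}\subset\hat N$, where $V=(V_1,V_2)$ is given by
\begin{equation}\label{V}
t_s\big((x,y_s+V_1),z\big)=t+\xi,\qquad V_2=w .
\end{equation}
By \eqref{crude},
\begin{equation}\label{Vcrude}
V_1=O(\rho\,\sigma^{2+\kappa}),\qquad V_2=O(\rho^2\sigma^{2+\kappa}).
\end{equation}
Fix $z$ and $r\in[R\delta,2R\delta]$. Cut the slice of the fibre over $z$ at radius $r$ on each end, and project the inner part to $\C^2$. We obtain a surface of area $O(\delta^2)$ whose four boundary circles are permuted by $Q_8$. On this surface $dx\wedge dy=O(\delta^2)$, since in local unitary coordinates adapted to it this form is a unit multiple of $A\,dx\wedge d\bar x$. Stokes' theorem for the $Q_8$-invariant primitive $\frac12(x\,dy-y\,dx)$ gives $\oint_{|x|=r}(y_s+V_1)\,dx=O(\delta^4)$. The same bound holds for $y_s$ by \eqref{sheet}. Thus
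\begin{equation}\label{flux}
\oint_{|x|=r}V_1\,dx=O(\delta^4).
\end{equation}

\emph{Step 3: the moments of the source.} Let $D'$ be the linearisation of $\mathcal E_{\lambda,s}$ at $U_s$. It does not depend on $t$. Let $\chi$ be a function of $|x|/\delta$ which rises from $0$ to $1$ on $R\delta\le|x|\le2R\delta$, and consider the smooth section $g=D'(\chi V)$ on $\hat N$. Both $U_s$ and $U_s+V$ solve the equation, so $D'V$ is a quadratic Taylor remainder. By \eqref{graded} with $r=\rho$ and by \eqref{Vcrude},
\[
g=(\chi_{\bar x}V_1+g_A,\ g_B),\qquad g_A=O(\rho^2\sigma^{4+2\kappa}),\qquad g_B=O(\rho\,\sigma^{4+2\kappa}).
\]
The other terms containing $d\chi$ have been included in $g_A$ and $g_B$. This is allowed because they are supported where $\sigma\approx1$, and there \eqref{graded} bounds them by $O(\delta^2)$ and $O(\delta)$ respectively. Where $\rho\approx1$ we have only used that $\mathcal E_{\lambda,s}$ is uniformly smooth.

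The first component of $g$ is even in $x$ and the second is odd. For fixed $z$, the integrals in $x$ of $|g_A|$, $|x||g_B|$ and $|x|^2|\chi_{\bar x}V_1|$ over the unit disc are $\lesssim\delta^4$, since $\kappa>0$. The integral of $\chi_{\bar x}V_1$ is a constant multiple of an average of \eqref{flux} over $r$. Hence, for every $z$ and $2R\delta\le r\le1$,
\begin{equation}\label{moments}
\Big|\int_{|x|\le r}g\Big|+\Big|\int_{|x|\le r}x\,g\Big|+\Big|\int_{|x|\le r}\bar x\,g\Big|+\int_{|x|\le r}|x|^2|g|\ \lesssim\ \delta^4 .
\end{equation}
Moreover $|g|\lesssim\delta^4\rho^{-3}$ for $|x|\ge2R\delta$. The same statements hold for the derivatives of $g$ in $\lambda$ and $\log t$.

\emph{Step 4: the Green operator.} On the compact orbifold $\hat N/\langle\iota\rangle$, the elliptic operator $D'$ is a small perturbation of $D$. It is therefore an isomorphism on sections with $\int w\,d\mu=0$, and $\chi V$ is such a section. Its inverse is a pseudodifferential operator of order $-1$ depending uniformly smoothly on $(\lambda,s)$. The Schwartz kernel $\mathbf G$ of the inverse thus satisfies $|\nabla^j_{n'}\mathbf G(n,n')|\lesssim d(n,n')^{-3-j}$ for $j\le2$, and so does $\partial_\lambda\mathbf G$.

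Let $n\in\hat N$, let $r$ be a small fixed multiple of $\rho(n)$, and assume $r\ge2R\delta$. Split the integral $V(n)=\int\mathbf G(n,n')g(n')$ at $|x'|=r$. On the inner part, expand $\mathbf G$ to first order in $x'$ with a second order remainder. By \eqref{moments} this part is
\[
\lesssim\delta^4\int_T(r+|z'|)^{-5}\lesssim\delta^4r^{-3}.
\]
The outer part is $\lesssim\delta^4\int_{|x'|\ge r}d(n,n')^{-3}\rho(n')^{-3}\lesssim\delta^4r^{-2}$. So $|V|\lesssim\delta^4\rho^{-3}$. Differentiating under the integral gives the same bound for the derivatives of $V$ in $\lambda$, in $\log t$, and in both.

Finally, by \eqref{V} we have $w=V_2$, while $(t+\xi)/\rho^4$ is a uniformly smooth function of $V_1/\rho$ which vanishes at $V_1=0$. This transfers the bounds to $v$.
\end{proof}

We can now prove the precise form of Theorem \ref{intro_stability}.

\begin{thm}[Stability of torus fibrations]\label{stability}
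There are $m\in\mathbb N$ and $t_0,\epsilon_0>0$ with the following property. Let $\Phi'$ be an $H$-invariant $\Spin(7)$-structure on $\{|t|<1\}\subset W$ with $\epsilon=\nm{\Phi'-\Phi}_{C^m}<\epsilon_0$. Then there is a bi-Lipschitz open embedding $u:\{|t|<t_0\}\to W$ such that:
\begin{itemize}
\item[i)] $u$ takes each smooth fibre to a $\Phi'$-Cayley torus, and each singular fibre to a union of four $\Phi'$-Cayley suborbifolds meeting along a two-torus;
\item[ii)] $u$ is smooth on $\{t\ne0\}$ and $\mathrm{dist}(u,\id)+|du-\id|\lesssim\epsilon$; on each fibre with $|t|\ge t_0/4$ its $C^2$-distance from the identity is $\lesssim\epsilon$;
\item[iii)] $u$ commutes with $H$ and with every symmetry that preserves $\Phi'$.
\end{itemize}
\end{thm}

\begin{proof}
Take $\lambda=\epsilon$. For $t\ne0$ define $u$ by \eqref{u}, with $v$ from Proposition \ref{existence}. It is smooth there by elliptic regularity. For $t=0$ put $u=\Psi$. As $|v|\lesssim\delta$, the map $u$ is continuous.

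Proposition \ref{existence} gives $\nm v_\cX+\nm{\partial_sv}_\cX+\nm{\partial_{\bar s}v}_\cX\lesssim\epsilon$. This bounds $|v|/\rho$ and the derivatives of $v$ along the fibres and in $s$ by a multiple of $\epsilon$, and it gives the $C^2$ bound in ii). The horizontal lift of $\partial_t$ has length $\approx\rho^{-3}$, so by Proposition \ref{sharp} the derivative of $v$ along a unit horizontal vector is also $\lesssim\epsilon$. Hence $|du-\id|\lesssim\epsilon$ on $\{t\ne0\}$. The complement has codimension two, so in a uniform atlas of orbifold charts $u-\id$ has Lipschitz constant $\lesssim\epsilon$. Being also $C^0$-close to the identity, $u$ is a bi-Lipschitz open embedding.

It remains to undo the two changes of coordinates of Section \ref{singular}. Every step of the construction is either explicit or the unique solution of an equivariant equation, which gives iii).
\end{proof}

\section{Gluing construction of torus fibrations}

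We use a variant of Joyce's generalised Kummer construction \cite{Joy} in which the fibres keep unit size while the base grows. For elliptic K3 surfaces, ALG spaces are glued in this way in \cite{CVZ}.

\subsection{The orbifolds}

On $\R^4$ let $\omega_1=dx_{01}+dx_{23}$, $\omega_2=dx_{02}+dx_{31}$ and $\omega_3=dx_{03}+dx_{12}$. For large $L$ put $B_L=\R^4/4L\Z^4$ and $T^4=\R^4/\Z^4$, with coordinates $b$ and $\theta$. Their product has the Cayley form
\[
\Phi_\fl=db_{0123}+d\theta_{0123}-\sum_{j=1}^3\omega_j(b)\wedge\omega_j(\theta).
\]
It comes from a Calabi--Yau structure with holomorphic coordinates $b_0+ib_1$, $b_2+ib_3$, $\theta_0-i\theta_1$ and $\theta_2-i\theta_3$, and likewise after cyclic permutations of $1,2,3$. Let $R_j$ fix $\theta_0,\theta_j$ and negate the other two coordinates. For a sign $\varepsilon=\pm1$, the involutions
\begin{align*}
\gamma_0(b,\theta)&=(-b_0,\,-b_1,\,-b_2,\,-b_3;\ \theta),\\
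\gamma_1(b,\theta)&=(b_0,\,b_1,\,-b_2,\,2L-b_3;\ \varepsilon R_1\theta),\\
\gamma_2(b,\theta)&=(b_0,\,2L-b_1,\,b_2,\,-b_3;\ \varepsilon R_2\theta),\\
\gamma_3(b,\theta)&=(b_0,\,-b_1,\,2L-b_2,\,b_3;\ \varepsilon R_3\theta)
\end{align*}
commute and preserve $\Phi_\fl$. We consider three cases:
\begin{center}
\begin{tabular}{cccc}
case & $\varepsilon$ & group $\Gamma$ & circle factor\\ \hline
(a) & $-1$ & $\langle\gamma_1,\gamma_2,\gamma_3\rangle$ & $b_0$\\
(b) & $+1$ & $\langle\gamma_0,\gamma_1,\gamma_2,\gamma_3\rangle$ & $\theta_0$\\
(c) & $-1$ & $\langle\gamma_0,\gamma_1,\gamma_2,\gamma_3\rangle$ & none
\end{tabular}
\end{center}
The last column gives the coordinate on which $\Gamma$ acts trivially. In all cases $\Gamma$ commutes with the group $\tilde H$ generated by the two-torsion translations of $T^4$ and by $\iota(b,\theta)=(b,-\theta)$.

Put $\gamma_4=\gamma_0\gamma_1\gamma_2\gamma_3$, which acts on $T^4$ by $\varepsilon$. Every nontrivial element other than $\gamma_0,\dots,\gamma_4$ translates some $b_j$ by $2L$, so it acts freely on $B_L$. In the coordinates $b/L$, the fixed set of $\gamma_1$ is given by $b_2$ even and $b_3$ odd, and those of $\gamma_2,\gamma_3$ follow by cyclic permutation. Each consists of four tori, which $\Gamma$ permutes transitively. The fixed points of $\gamma_0$ have all coordinates even, and those of $\gamma_4$ have $b_0$ even and $b_1,b_2,b_3$ odd. The components of these five sets are thus at mutual distance at least $L$.

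We modify $(B_L\times T^4)/\Gamma$ over the $L/3$-neighbourhoods of these sets.
\begin{itemize}
\item Near a fixed torus of $\gamma_1,\gamma_2$ or $\gamma_3$, use the corresponding holomorphic coordinates. Let $a,\zeta$ be the base and fibre coordinates which are negated, and $s,z$ the other two. The neighbourhood is an open subset of $(\C\times E)/\{\pm1\}\times T\times\C$, divided by a group of symmetries acting freely on the last factor. We replace $(\C\times E)/\{\pm1\}$ by $X$.
\item Near a fixed point of $\gamma_0$ in cases (b) and (c), and of $\gamma_4$ in case (b), the neighbourhood is an open subset of $\R^4/\{\pm1\}\times T^4$. We replace $\R^4/\{\pm1\}$ by the Eguchi--Hanson space of unit scale.
\end{itemize}
We obtain a compact orbifold $Y$ with an action of $\tilde H$, a fibration $f:Y\to B$, and a zero section $Z$. It has transverse singularity $\C^2/\{\pm1\}$ along three disjoint four-manifolds. In case (c) it also has $32$ points $\R^8/\{\pm1\}$, which come from $\gamma_4$ and lie on two fibres $T^4/\{\pm1\}$.

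In cases (a) and (b) we have $Y=M_a\times S^1$ and $Y=M_b\times S^1$. In case (a) the base is $S^3\times S^1$, because the quotient of the three-torus by $\gamma_1,\gamma_2,\gamma_3$ is the Euclidean orbifold structure on $S^3$ with singular set the Borromean rings \cite[Chapter 13]{Thu}. In case (b) all isolated singular points of the base have been resolved, so $B$ is a closed four-manifold.

\subsection{Torsion-free structures and their holonomy}

On the end of each model its Cayley form is $\Phi_\fl+d\beta$ for an invariant three-form $\beta$. For $W$, Lemma \ref{ALG} and radial integration from infinity give an exponentially decaying $\beta$. For the Eguchi--Hanson space $|\nabla^j\beta|\lesssim r^{-3-j}$. Cutting off $\beta$ between the radii $L/4$ and $L/3$ gives a closed four-form $\Theta_L$ on $Y$. On the cut-off regions, whose volume is $\lesssim L^4$, all derivatives of $\Theta_L-\Phi_\fl$ are $\lesssim L^{-4}$. There we project $\Theta_L$ to the nearest Cayley form. This gives a $\Spin(7)$-structure $\Phi_L$ on $Y$ of uniformly bounded geometry, and $\psi=\Theta_L-\Phi_L$ satisfies $\nm\psi_{L^2_k}\lesssim L^{-2}$ for each $k$.

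The following is Joyce's perturbation argument \cite[Section 13.6]{Joy}, which becomes short when the geometry is bounded.

\begin{prop}\label{torsionfree}
Fix $m$. For large $L$ there is a torsion-free $\Spin(7)$-structure $\tilde\Phi_L$ on $Y$ with $\nm{\tilde\Phi_L-\Phi_L}_{C^m}\lesssim L^{-2}$. It is invariant under $\tilde H$ and, in cases (a) and (b), under the circle action.
\end{prop}

\begin{proof}
Anti-self-dual four-forms are tangent to the space of Cayley forms \cite[Section 10.5]{Joy}. So for small anti-self-dual $\eta$, the nearest Cayley form to $\Phi_L+\eta$ is $\Phi_L+\eta-Q(\eta)$, where $Q$ is a smooth pointwise map vanishing to second order. This form is closed if $d\eta=d(\psi+Q(\eta))$.

For a four-form $\chi$ with coexact part $\chi'$, put $\mathcal S\chi=\chi'-*\chi'$. This form is anti-self-dual and satisfies $d\mathcal S\chi=d\chi$, $|d^*\mathcal S\chi|=|d\chi|$ and $\nm{\mathcal S\chi}_{L^2}\le2\nm\chi_{L^2}$. By interior estimates $\mathcal S$ is bounded on $L^2_k$ uniformly in $L$. For $k>m+4$, the multiplication estimates in $L^2_k$ and its embedding into $C^m$ are uniform as well. Hence $\eta\mapsto\mathcal S(\psi+Q(\eta))$ is a contraction of a ball of radius $\approx L^{-2}$. Its fixed point is smooth by elliptic regularity and invariant by uniqueness. A closed Cayley form is torsion-free.
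\end{proof}

\begin{prop}\label{holonomy}
For large $L$ the holonomy of $\tilde\Phi_L$ is $G_2$ in cases (a) and (b), and $\Spin(7)$ in case (c).
\end{prop}

\begin{proof}
Let $V_j\subset\R^8$ be the $(-1)$-eigenspace of the linear part of $\gamma_j$, for those $j\le3$ with $\gamma_j\in\Gamma$. Put $\mathfrak h_j=\mathfrak{spin}(7)\cap\mathfrak{so}(V_j)\simeq\mathfrak{su}(2)$. This is the limit at infinity of the holonomy algebra of the corresponding model. By the Ambrose--Singer theorem, that holonomy algebra is spanned by finitely many curvature operators transported along fixed paths in the model.

Form the same operators for $\tilde\Phi_L$, and transport them to a base point in the flat region along paths of length $\lesssim L$. The connections of $\tilde\Phi_L$ and $\Phi_L$ differ by $\lesssim L^{-2}$, so their parallel transports differ by $\lesssim L^{-1}$. Thus the holonomy algebra of $\tilde\Phi_L$ contains elements converging to a basis of each $\mathfrak h_j$. For large $L$ its dimension is therefore at least that of the algebra $\mathfrak h$ generated by the $\mathfrak h_j$.

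A subspace invariant under $\mathfrak h_j$ either contains $V_j$ or is orthogonal to it. Any two of the $V_j$ intersect nontrivially, so $\mathfrak h$ acts irreducibly on their sum. In cases (a) and (b) this sum is the orthogonal complement of the circle direction. The only proper subalgebras of $\mathfrak g_2$ acting irreducibly on $\R^7$ have dimension three, so $\mathfrak h=\mathfrak g_2$. The generator of the circle action is a Killing field on a compact Ricci-flat orbifold, hence parallel, and so the holonomy is exactly $G_2$. In case (c), $\mathfrak h$ contains the $\mathfrak g_2$ of case (a), which is maximal in $\mathfrak{spin}(7)$. It also contains $\mathfrak h_0$, which does not fix $\partial/\partial b_0$. Hence $\mathfrak h=\mathfrak{spin}(7)$.
\end{proof}

\subsection{The fibrations}

\begin{thm}[Existence of Cayley torus fibrations]\label{cayley}
In all three cases and for all large $L$, the orbifold $(Y,\tilde\Phi_L)$ has a fibration by Cayley tori over $B$. Locally on $B$ it is topologically equivalent to $f$.
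\end{thm}

\begin{proof}
Pull $\tilde\Phi_L$ back to each of the three copies of $\{|t|<1\}\subset W$. By Proposition \ref{torsionfree}, Theorem \ref{stability} applies for large $L$, and by part iii) the embeddings $u$ descend to $Y$. Each $u$ is injective, commutes with $\iota$ and is close to the identity, so $u^{-1}(Z)=Z$ on its domain. Each perturbed fibre therefore meets $Z$ exactly once, and we label it by that point of $Z\simeq B$.

Outside the regions $\{|t|\le t_0/4\}$ we use Lemma \ref{smooth}, whose Cayleys are labelled in the same way. Near the two fibres $T^4/\{\pm1\}$ of case (c) we apply it on the double cover, and the result descends by uniqueness. On the overlaps the two families agree, by part ii) of Theorem \ref{stability} and the uniqueness in Lemma \ref{smooth}.

We have thus defined a compact Cayley $N_b'$ for every $b\in B$, at distance $\lesssim L^{-2}$ from $f^{-1}(b)$. Over every ball of a small fixed radius in $B$, these Cayleys are the images of fibres of $f$ under an open embedding close to the identity. Hence they are pairwise disjoint and cover $Y$. The map which sends $N'_b$ to $b$ is the required fibration.
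\end{proof}

Case (c), together with Proposition \ref{holonomy}, proves Theorem \ref{intro_spin7}. To descend to seven dimensions we use a calibration argument from \cite[Section 4.3]{Eng}.

\begin{proof}[Proof of Theorem \ref{intro_g2}]
Let $M$ be $M_a$ or $M_b$. Since the circle direction is parallel, $M$ inherits a torsion-free $G_2$-structure $\phi$ with holonomy $G_2$. In particular $b^1(M)=0$, so after a gauge transformation $Y=M\times S^1$ is a Riemannian product and
\[
\tilde\Phi_L=d\tau\wedge\phi+*\phi ,
\]
where $\tau$ is the arc length on $S^1$. Both summands are calibrations. If one of them has integral zero over a compact Cayley, then the integral of the other is the volume, so the other calibrates it. These integrals depend only on the homology class, so we may compute them on a fibre of $f$ in the flat region.

In case (a) the form $d\tau$ is exact on such a fibre, so the integral of $d\tau\wedge\phi$ vanishes. Each smooth $N'_b$ is therefore a coassociative in some slice $M\times\{\tau\}$, and by continuity so is each singular one. Thus $M\times\{0\}$ is a union of fibres, and they are parametrised by its intersection with $Z$, which is $S^3$. The fibration is equivariant under the circle action. Its discriminant differs from that of $f$ by a map which is Lipschitz-close to the identity, so it is still the Borromean rings.

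In case (b) a fibre of $f$ is a product with $S^1$, so the integral of $*\phi$ vanishes. Each $N'_b$ is then calibrated by $d\tau\wedge\phi$, and hence equals $A_b\times S^1$ for an associative $A_b$. The $A_b$ form a fibration of $M$ over $B$. The smooth ones are $C^1$-small perturbations of three-tori, hence three-tori.
\end{proof}

\begin{rem}\label{manifolds}
After rescaling by $L^{-1}$ our metrics collapse along the fibres to a flat orbifold, as the SYZ picture predicts. Resolving the remaining singularities of $M_a$ and $M_b$ gives generalised Kummer manifolds in the sense of Joyce, but our proof does not extend to them. Each singular fibre acquires a fifth component, of multiplicity two, and no symmetry forces it to keep meeting the other four as it does in the holomorphic model. Whether a smooth compact manifold with holonomy $G_2$ or $\Spin(7)$ has a fibration by calibrated tori remains open.
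\end{rem}

\end{document}
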